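\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}

\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\newcommand{\id}{\mathrm{id}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}

\title{Blow-up for axisymmetric Euler equations on the 3-sphere and other closed 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Solutions of the 3-D Euler equations on the 3-sphere that commute with the Hopf field obey a closed system on the 2-sphere. Modin and Preston built a Zeitlin model for this system and observed rapid growth of vorticity. Here we prove that the system has smooth solutions that blow up in finite time. More generally, we settle the question for every nonzero Killing field on every closed oriented Riemannian 3-manifold: some smooth invariant solution blows up if and only if the field generates a circle action and is not parallel. In that case, smooth data with arbitrarily short lifespan are dense among invariant data in $W^{1,p}$ for all $p<\infty$. As a consequence, the vorticity in the Zeitlin model admits no bound that is uniform in the matrix size.
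\\[1ex]
\textbf{Keywords:} axisymmetric Euler equations, finite-time blow-up, Killing field, Hopf fibration, Jacobi equation, Zeitlin's model
\\[1ex]
\textbf{MSC2020:} 35Q31, 35B44, 58D05, 76M60, 53D50
\end{abstract}

\tableofcontents

\section{Introduction}

Euler's equations for an ideal fluid have global smooth solutions in two dimensions. Between two and three dimensions lie the \emph{axisymmetric} solutions, which commute with a Killing field $K$ on a Riemannian 3-manifold. They depend on two spatial variables, and they are geodesics, in the sense of Arnold~\cite{Ar}, on the group of volume preserving diffeomorphisms that preserve $K$ (see~\cite{LMP}). For the Hopf field on the round 3-sphere, the stream function $\psi$ and the swirl $\sigma$ descend to $S^2$, where they satisfy
\begin{equation}\label{hopf}
\Delta\dot\psi+\{\psi,\Delta\psi+\sigma\}=0,\qquad \dot\sigma+\{\psi,\sigma\}=0.
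\end{equation}
Modin and Preston~\cite{MP} discretized this system by matrices. In their simulations the vorticity grows at least exponentially until resolution is lost. They left open how fast it can grow, and whether there is a mechanism for blow-up.

In this paper we prove that \eqref{hopf} has smooth solutions that blow up in finite time. The proof works in any geometry and yields a classification (Theorem~\ref{classification}). \emph{For a nonzero Killing field $K$ on a closed, connected, oriented Riemannian 3-manifold, some smooth axisymmetric solution blows up if and only if the flow of $K$ is periodic and $K$ is not parallel.} In that case every smooth axisymmetric velocity is a $W^{1,p}$ limit of smooth ones that blow up arbitrarily soon (Theorem~\ref{main}). The singularities we construct form on a single orbit, with bounded velocity, along geodesics without conjugate points. The Zeitlin model detects them: the time integral of its vorticity norm over a fixed interval diverges with the matrix size (Theorem~\ref{zeitlin}).

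In flat space much has recently become known. Elgindi~\cite{El} found axisymmetric blow-up for $C^{1,\alpha}$ velocities, and Chen and Hou~\cite{CH} found it for smooth data at a solid wall. C\'ordoba and Mart\'inez-Zoroa~\cite{CM} built forced singularities from a cascade of ever shorter waves (see also~\cite{CLM}), and Alp\"oge and Buckmaster~\cite{AB} made the force smooth. Smooth unforced blow-up without axisymmetry is due to OpenAI~\cite{OA} on $\R^3$ (see the exposition~\cite{Zh}) and to Alp\"oge, Buckmaster, and Coiculescu~\cite{ABC} on $\mathbb T^3$. Closest to our work is that of Shao, Wei, and Zhang~\cite{SWZ}. Building on a Boussinesq construction by Chen, Hou, and Xiang, they show that any smooth swirl-free axisymmetric field of class $H^\infty(\R^3)$ blows up after a suitable swirl is added. Their singularity is driven by the centrifugal force, which comes from the variation of $|K|$. The Hopf field has constant length, so this force is absent from \eqref{hopf}. We shall see that the curvature of the fibration can take its place.

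Our proof is also a cascade, and it borrows several ideas. From~\cite{OA} we take the high-order expansion of a wave packet, the use of a boundary value problem in time to avoid growing modes, and the sawtooth profile that preserves a one-sided bound on the pressure Hessian. Such bounds go back to Brenier~\cite{Br}. The time cutoff, the smoothing at each step, and the slowly increasing orders of differentiation have counterparts in~\cite{ABC}. With symmetry there is a further difficulty: a wave amplifies its successor efficiently only while its own shear nearly vanishes. In the forced constructions of Alp\"oge and Buckmaster the force is tuned to arrange this, whereas in~\cite{SWZ} one waits for the first zero of the shear.

Two further ingredients keep the argument short and independent of the geometry. First, without any force, we steer the shear of each wave to an almost \emph{double} zero, and we show that this configuration reproduces itself (section~\ref{sec:return}). The resulting gain is exponential in a parameter in which all losses are polynomial. Second, we correct approximate geodesics by the ordinary inverse function theorem in one Sobolev space (section~\ref{sec:jacobi}). This replaces the Gevrey estimates of~\cite{OA,SWZ}, which are not available for a general smooth metric.

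\section{Background}

\subsection{General aspects}

Let $(M,g)$ be a closed, connected, oriented Riemannian 3-manifold with volume form $\mu$. The Euler equations are
$$\dot u+\nabla_uu=-\nabla p,\qquad \diver u=0 .$$
We use two classical results. Smooth data have a unique smooth solution on a maximal interval $[0,T^*)$, and if $T<T^*$, then data nearby in $H^4$ have solutions on $[0,T]$ that stay nearby in $H^4$ (see~\cite{EM}). If $T^*<\infty$, then
\begin{equation}\label{bkm}
\int_0^{T^*}\lVert\curl u(t)\rVert_\infty\,dt=\infty
\end{equation}
(see~\cite{BKM} and \cite[Ch.~17]{Ta}).

Embed $M$ isometrically in some $\R^d$, and let $\Pi$ be the nearest point projection onto $M$. If a circle acts on $M$ by isometries, we take the embedding equivariant for an orthogonal action on $\R^d$, which is possible by~\cite{MS}.

A \emph{path} is a smooth family $X_t$, $0\le t\le T$, of orientation preserving diffeomorphisms of $M$. Points in the domain of $X_t$ are called \emph{labels}. We write $\lVert X\rVert_m$ for the $C^m$ norm on $[0,T]\times M$, and we put
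$$g_t=X_t^*g,\qquad \beta=\dot X\cdot dX,\qquad \cE(X)=\ddot X\cdot dX,\qquad X_t^*\mu=(\Jac X)\mu .$$
Let $\PP$ be the $L^2$ projection onto co-closed 1-forms, whose kernel consists of the exact forms. A \emph{geodesic} is a path with $\Jac X=1$ and $\PP\cE(X)=0$. Its velocity $u=\dot X\circ X^{-1}$ solves the Euler equations. We do not require $X_0=\id$.

For a time-dependent vector field $v$ on the labels, set
\begin{equation}\label{Mdef}
\cM v=\partial_t(g_tv)+\iota_vd\beta=dX^{T}\big(dX\,\dot v+2(\nabla_tdX)v\big),
\end{equation}
where $\nabla_t$ is the covariant derivative along trajectories. If $\dot Y=v\circ Y$, then the form $\beta$ of the path $X\circ Y$ is $Y^*(\beta+g_tv)$. Differentiating in time gives
\begin{equation}\label{compose}
\cE(X\circ Y)=Y^*\big(\cE(X)+\cM v+g_t\nabla^t_vv\big)\quad\text{modulo exact forms},
\end{equation}
where $\nabla^t$ is the Levi-Civita connection of $g_t$. Define also
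$$\cH=-(\nabla_t^2dX)(dX)^{-1}.$$
For a geodesic, $\cH=\nabla^2p+R(\cdot,u)u$. We write $\cH\le\Lambda$ if $g(\cH\eta,\eta)\le\Lambda|\eta|^2$ for all $\eta$, at all labels and times. From \eqref{Mdef},
\begin{equation}\label{jacobi}
\cM\dot w=dX^T(\nabla_t^2\eta+\cH\eta)\qquad\text{for}\quad\eta=dX\,w .
\end{equation}
The Jacobi fields along a geodesic are the fields $dX\,w$ with $\diver w=0$ and $\PP\cM\dot w=0$.

Our estimates involve a parameter $Q\ge2$, and in sections~\ref{sec:jacobi}--\ref{sec:return} we assume $Q^{-1}\le T\le1$. We write
$$A=O(B)\quad\text{or}\quad |A|\lesssim B\qquad\text{if}\qquad |A|\le Q^CB .$$
The exponent may depend on the fixed geometry and on the orders of differentiation, but not on $Q$ or on the path. Ordinary constants are absorbed in this notation. If $\Jac X=1$, such bounds for the derivatives of $X$ imply such bounds for those of $X^{-1}$.

\subsection{Axisymmetry and short waves}\label{sub:axi}

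Suppose that $K$ generates an effective isometric circle action. The free orbits fill a dense open set. Around one of them fix a tube $U\simeq\Sigma\times S^1$, where $\Sigma$ is a disc, and coordinates valid near $\overline U$ in which
$$K=\partial_3,\qquad \mu=dx^1\wedge dx^2\wedge dx^3 .$$
Let $\vartheta=K^\flat/|K|^2$ be the connection form. To a velocity $u$ we associate the \emph{effective gravity}
\begin{equation}\label{gravity}
G=\iota_ud\vartheta+g(u,K)\,d|K|^{-2}.
\end{equation}
The second term is centrifugal, while the first comes from the curvature of the fibration. For the Hopf field, $G=\pm d\psi$. Since $dK^\flat(u,z)=2g(\nabla_uK,z)$, we have
\begin{equation}\label{gravity2}
G(K)=0,\qquad |K|^2G(z)=2g(\nabla_uK,z)\quad\text{for }z\perp K .
\end{equation}

Let $X$ be an equivariant geodesic. Its swirl $\sigma=\beta(K)$ is a function of the label alone, because $\dot\beta$ is the differential of an invariant function. Fix a label $a\in U$ and a time interval on which $X_t(a)\in U$. Let $F(t)\in SL(2,\R)$ be the differential at $a$ of the map induced on $\Sigma$. We identify its target $\R^2$ with $K^\perp$ at $X_t(a)$, which defines lengths and inner products there. For a nonzero $e\in\operatorname{span}(\partial_1,\partial_2)$ and a nonzero covector $\xi$ with $\xi(e)=\xi(K)=0$, put
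$$E=Fe,\qquad \kappa=\xi F^{-1},\qquad s=d\sigma(e),\qquad \Gamma=G(E).$$
Note that $s$ is constant. The amplitude equation of geometric optics (cf.~\cite{LH}) now reduces to a scalar equation.

\begin{proposition}\label{amplitude}
If $y(t)$ solves
\begin{equation}\label{ode}
\partial_t\big(|E|^2\dot y\big)=s\,\Gamma y,
\end{equation}
then $V=(dX)^{-1}(\dot yE-sy|K|^{-2}K)$ lies in $\ker\xi$ and satisfies $\cM V=\varpi\xi$, where
\begin{equation}\label{varpi}
|\kappa|^2\varpi=2\kappa\big((\nabla_tdX)V\big)=2\dot y\,\kappa(\nabla_tE)-sy\langle\kappa,G\rangle .
\end{equation}
\end{proposition}

\begin{proof}
With $\vartheta_t=X_t^*\vartheta$ we have $V=\dot ye-(\dot y\vartheta_t(e)+sy|K|^{-2})K$, and
$$g_t(V,K)=-sy,\qquad g_t(V,e)=|E|^2\dot y-sy\vartheta_t(e).$$
Invariance of $\beta$ gives $\iota_Kd\beta=-d\sigma$. Hence $(\cM V)(K)=0$ and
$$(\cM V)(e)=\partial_t(|E|^2\dot y)-sy\big(\partial_t\vartheta_t(e)-s|K|^{-2}\big).$$
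By Cartan's formula, $\partial_t\vartheta_t=X_t^*G+|K|^{-2}d\sigma$, so the last bracket equals $\Gamma$. Thus $\cM V$ is a multiple $\varpi\xi$ of $\xi$. By \eqref{Mdef}, this means that $dX\,\dot V+2(\nabla_tdX)V=\varpi\kappa^\sharp$. Applying $\kappa$ gives the first equality in \eqref{varpi}. For the second, use $(\nabla_tdX)K=\nabla_uK$ and \eqref{gravity2}, and note that $(dX)^{-1}E$ is constant modulo $K$.
\end{proof}

\section{The Jacobi equation and exact geodesics}\label{sec:jacobi}

The initial value problem for the Jacobi equation can lose a factor exponential in $Q$. The boundary value problem loses only a power, provided that $\cH$ is bounded above. No symmetry is needed for this.

\begin{proposition}\label{linear}
Let $k\ge4$ be even, and let $X$ be a path with $\Jac X=1$, $\lVert X\rVert_{2k+2}\le Q$, and $\cH\le4$. For every 1-form $S\in C^{k-2}_tH^k$ there is a unique divergence-free $w\in C^k_tH^k$ with
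$$\PP\cM\dot w=\PP S,\qquad w(0)=w(T)=0 .$$
It satisfies $\lVert w\rVert_{C^k_tH^k}\lesssim\lVert S\rVert_{C^{k-2}_tH^k}$.
\end{proposition}

\begin{proof}
On divergence-free fields that vanish at $t=0,T$, consider
$$\mathfrak b(w,w')=-\iint(\cM\dot w)(w')=\iint g_t(\dot w,\dot w')-d\beta(\dot w,w').$$
Put $\eta=dX\,w$. By \eqref{jacobi} and the Poincar\'e inequality along each trajectory,
$$\mathfrak b(w,w)=\iint|\nabla_t\eta|^2-g(\cH\eta,\eta)\ge\Big(1-\frac4{\pi^2}\Big)\iint|\nabla_t\eta|^2 .$$
Hence $\lVert w\rVert^2_{H^1_tL^2}\lesssim\mathfrak b(w,w)$, which gives uniqueness.

By the Lax--Milgram lemma we can solve the problem projected onto finitely many divergence-free eigenfields of the Hodge Laplacian $\Delta$. The operator $L=(1-\Delta)^{k/2}$ preserves their span. It has scalar principal symbol, so its commutators with $g_t$ and $d\beta$ have order $k-1$. Testing with $L^2w$ and comparing with $\mathfrak b(Lw,Lw)$ therefore gives
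$$\lVert w\rVert_{H^1_tH^k}\lesssim\lVert S\rVert_{L^2_tH^k}+\lVert w\rVert_{H^1_tH^{k-1}} .$$
Interpolation with the $H^1_tL^2$ bound removes the last term, at the cost of a power of $Q$. We then pass to the limit in the number of eigenfields.

The same argument at a fixed time shows that $\PP g_t$, acting on divergence-free $H^k$ fields, has an inverse of norm $O(1)$. So we can solve the equation for $\ddot w$ in terms of $\dot w$ and $S$, and the time derivatives are bounded successively.
\end{proof}

We turn to the nonlinear problem. The next result gives polynomial bounds on \emph{all} derivatives, although it assumes them for finitely many. This prevents a loss of derivatives in the cascade.

\begin{proposition}\label{shadow}
For every $k$ there are numbers $r$, $C$, and $C_m$, $m\ge0$, with the following property. Let $\bar X$ be an equivariant path with
$$\lVert\bar X\rVert_r\le Q,\qquad \cH\le3,\qquad \lVert\Jac\bar X-1\rVert_r+\lVert\PP\cE(\bar X)\rVert_r\le Q^{-C}.$$
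Then there is an equivariant geodesic $X$ on the same time interval with $\lVert X-\bar X\rVert_k\le Q^{-1}$ and $\lVert X\rVert_m\le Q^{C_m}$ for all $m$.
\end{proposition}

\begin{proof}
It suffices to obtain closeness in $C^{k-2}$ for every even $k\ge4$. Take $r=2k+12$ and write $\delta=Q^{-C}$. The exponents hidden in $O(\cdot)$ below do not depend on $C$, whereas the $C_m$ do.

\emph{Smoothing.} Apply $e^{\delta\Delta}$ to the components of $\bar X$. Extend the result in time by a linear extension operator, mollify in time at scale $\delta$, and compose with $\Pi$. This gives an equivariant path $X^\circ$ with $\lVert X^\circ-\bar X\rVert_{r-4}=O(\delta)$ and $\lVert X^\circ\rVert_m\le Q^{C_m}$ for all $m$. (A local diffeomorphism of degree one is a diffeomorphism.) Its Jacobian $\varrho$ has mean one, and $\lVert\varrho-1\rVert_{r-5}=O(\delta)$.

Following Moser~\cite{Mo}, let $\varphi_t$ be the flow from $h=0$ to $h=1$ of
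$$\frac{\nabla\Delta^{-1}(1-\varrho)}{1-h+h\varrho},$$
so that $\varphi_t^*(\varrho\mu)=\mu$. This field is $O(\delta)$ in $C^{r-5}$. In particular its gradient is at most one, so Gr\"onwall's inequality bounds each derivative of $\varphi$ by a power of $Q$. Thus $\hat X=X^\circ\circ\varphi$ is equivariant and satisfies
$$\Jac\hat X=1,\qquad\lVert\hat X-\bar X\rVert_{r-6}=O(\delta),\qquad\lVert\hat X\rVert_m\le Q^{C_m}\quad\text{for all }m .$$
For large $C$ it also satisfies $\cH\le4$.

\emph{Correction.} For vector fields $w\in C^k_tH^k$ that vanish at $t=0,T$, put
$$X^w=\Pi(\hat X+d\hat X\,w),\qquad\Psi(w)=\big(\PP\cE(X^w),\ \Jac X^w-1\big).$$
The second component lies in $C^k_tH^{k-1}$, has mean zero, and vanishes at $t=0,T$. The first is co-closed and lies in $C^{k-2}_tH^k$. Indeed, $d(f\,dh)=df\wedge dh$ and $H^{k-1}$ is an algebra, so
$$\lVert\PP(f\,dh)\rVert_{H^k}\le c\big(\lVert df\wedge dh\rVert_{H^{k-1}}+\lVert f\,dh\rVert_{L^2}\big)\le c'\lVert f\rVert_{H^k}\lVert h\rVert_{H^k}.$$
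Hence $\Psi$ is a smooth map between these Banach spaces. On a ball whose radius is a fixed negative power of $Q$ we have $D^2\Psi=O(1)$. Moreover $\Psi(0)=O(\delta)$. Linearizing \eqref{compose} gives
$$D\Psi(0)w=\big(\PP\cM\dot w+\PP\iota_wd\cE(\hat X),\ \diver w\big).$$
The term with $d\cE=d\PP\cE$ is an operator of norm $O(\delta)$. Without it, we solve $D\Psi(0)w=(S,j)$ by subtracting $\nabla\Delta^{-1}j$ from $w$ and applying Proposition~\ref{linear}. So $D\Psi(0)^{-1}=O(1)$.

If $C$ is large, the contraction principle gives a zero $w=O(\delta)$ of $\Psi$. It is unique in a ball independent of $C$, and therefore invariant. Set $X=X^w$.

\emph{Regularity.} We use relabeling, in the spirit of~\cite{EM}. Compose the flows of finitely many divergence-free fields that span every tangent space. This gives volume preserving diffeomorphisms $\Phi_z$, $z\in\R^l$, such that $\Phi_0=\id$ and $z\mapsto\Phi_z(a)$ is a submersion at $z=0$ for every $a$. Let $\Psi_z$ be the map built from $\hat X\circ\Phi_z$. It is smooth in $(z,w)$, and each derivative is bounded by a power of $Q$.

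Relabeling preserves geodesics, so the small zero of $\Psi_z$ is $\Phi_z^*w$, which corresponds to $X\circ\Phi_z$. By the implicit function theorem, $z\mapsto X\circ\Phi_z\in C^k_tH^k$ is smooth near $0$, and each derivative at $0$ is bounded by a power of $Q$. By the submersion property, the same holds for all spatial derivatives of $X$ and $\dot X$, and hence of $u$. The equations $\dot u=-\PP\nabla_uu$ and $\dot X=u\circ X$ then bound the time derivatives.
\end{proof}

\section{Wave packets and their correction}\label{sec:wave}

We now add a short wave to a geodesic. The following definition collects what we need from its amplitude.

\begin{definition}\label{ray}
Let $X$ be an equivariant geodesic on $[0,T]$. A \emph{ray of size $Q$} consists of $a,e,\xi$ as in section~\ref{sub:axi}, an interval $[t_0,t_1]\subset[0,T]$, and a positive solution $y$ of \eqref{ode} on it with $y(t_1)=1$, such that:
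\begin{itemize}
\item[(R1)] $|e|$, $|\xi|$, $|s|$, and $t_1-t_0$ lie in $[Q^{-1},Q]$, and the points $a$ and $X_t(a)$, $t_0\le t\le t_1$, lie in $U$ at distance at least $Q^{-1}$ from $\partial U$;
\item[(R2)] $|\dot y|\le Qy$, and $y(t')\le Qy(t)$ for $t'\le t$;
\item[(R3)] $\varpi\ge0$ on $[t_0,t_1]$;
\item[(R4)] at $t=t_1$ we have $\Gamma=0$, $s\dot\Gamma\ge Q^{-1}$, and $-s\langle\kappa,G\rangle\ge Q^{-1}$.
\end{itemize}
The \emph{gain} of the ray is $-\log y(t_0)$.
\end{definition}

Condition (R4) is used only in the next section. From now on, primes mark the quantities that belong to a new geodesic $X'$.

\begin{proposition}\label{wave}
For every $k\ge4$ there are $r$, $C$, and $C_m$ with the following property. Let $X$ be an equivariant geodesic with $\lVert X\rVert_r\le Q$ and $\cH\le\Lambda\le2$, and let $0<A\le Q$. Consider a ray of size $Q$ for which
$$\text{(a) the gain is at least }C\log Q,\qquad\text{or}\qquad\text{(b) }t_0=0 .$$
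Then there is an equivariant geodesic $X'$ on $[0,t_1]$ such that:
\begin{itemize}
\item[(i)] $\lVert X'\rVert_m\le Q^{C_m}$ for all $m$, and $\cH'\le\Lambda+Q^{-1}$.
\item[(ii)] $|X'-X|$, $|\dot X'-\dot X|$, and $\lVert u'(0)-u(0)\rVert_{W^{1,k}}$ are at most $Q^{-1}$. The derivatives of $X'-X$ up to order $k$ are at most $Q^{-1}$ at labels whose distance from the orbit of $a$ is at least $Q^{-1}$. In case (a) this also holds at all labels for $t\le t_0$.
\item[(iii)] There are labels $a_\rho$ within $Q^{-1}$ of $a$, continuous in $\rho\in[0,1]$, such that the data of $X'$ at $a_\rho$ and of $X$ at $a$ are related by
$$X'=X,\quad F'=F\big(\id+\rho A(y-y(t_0))\,e\otimes\xi\big),\quad d\sigma'=d\sigma-\rho Asy(t_0)\xi,$$
up to errors of at most $Q^{-1}$ in $C^2([t_0,t_1])$.
\end{itemize}
\end{proposition}

\begin{proof}
All fields below are invariant, and $x$ denotes a general label. We regard $\xi$ as a constant 1-form on $U$, and fix an invariant function $\phi$ on $M$, with derivatives $O(1)$, such that $\phi(a)=0$ and $d\phi=\xi$ on $U$.

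\emph{The amplitude.} At each label $x$ near $a$, the conditions $V\in\ker\xi$ and $\cM V\in\R\xi$ form a linear ODE in the plane $\ker\xi$. Its coefficients and their derivatives are $O(1)$. Let $\mathcal U_x(t,t')$ be its propagator. At $x=a$, Proposition~\ref{amplitude} identifies this ODE with \eqref{ode}. By (R1), the identification and its inverse are $O(1)$. The solution of \eqref{ode} with data of unit size at $t'$ is
$$y(t)\Big(c_1+c_2\int_{t'}^t|E|^{-2}y^{-2}\Big),\qquad c_1=O(1/y(t')),\quad c_2=O(y(t')).$$
By (R2) we conclude, for $x=a$, that
\begin{equation}\label{propagator}
|\mathcal U_x(t,t')|\lesssim y(t)/y(t'),\qquad t_0\le t'\le t\le t_1 .
\end{equation}
Let $\ell=Q^{-C_*}$ with $C_*$ large. In the tube of radius $\ell$ around the orbit of $a$ the coefficients vary by $O(\ell)$, so Duhamel's formula extends \eqref{propagator} to that tube.

Let $V(t,x)$ solve the ODE with the same value at $t_0$ as the field $V$ of the ray, and write $\cM V=\varpi\xi$. Then $V$ and its derivatives are $O(y(t))$. By (R2), $y\le Q$, so (R3) and \eqref{varpi} give $\varpi=O(1)$ and $\varpi\ge-O(\ell)$ in the tube. The exponents so far do not depend on $C_*$.

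\emph{The profile.} Choose a $2\pi$-periodic function $f$ of mean zero, with $\lVert f\rVert_{C^m}\le c_m\ell^{-m}$, such that
$$-\ell\le f'\le2$$
and $f'$ decreases strictly from $1$ to $0$ on some interval. For $f'$ one can take a bump of height $2$ and width $\ell$, minus its mean. Let $\zeta$ be a cutoff supported in the $\ell$-tube and equal to one in the $\ell/2$-tube. In case (a), let $\chi(t)$ increase from $0$ to $1$ on $[t_0+\frac1{4Q},t_0+\frac1{2Q}]$ and be constant on either side. In case (b), let $\chi=1$. Fix $C_*$ so large that
\begin{equation}\label{ellchoice}
A\chi\zeta\varpi f'|\kappa|^2\ge-\frac1{2Q},\qquad\big\lVert A\chi\zeta\,|dX\,V|\,|\kappa|\big\rVert_{L^k(M)}\le\frac1{4Q}.
\end{equation}
From now on exponents may depend on $C_*$.

Let $\bar r,\bar C$ be the numbers given by Proposition~\ref{shadow} for this $k$, and fix an integer $N\ge\bar r\bar C+\bar r+3$. The construction below has $N$ steps, each of which uses finitely many derivatives of $X$. We take $r$ large enough to control $\bar r+10$ derivatives of everything constructed. The wavelength $\epsilon$ is a negative power of $Q$, chosen afterwards. Last of all we choose $C$ so that $y(t_0)\le\epsilon^N$ in case (a). By (R2), $y\le2\epsilon^N$ at those times in $[t_0,t_1]$ where $\chi\ne1$.

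\emph{The expansion.} We look for
$$v=\sum_{j=1}^N\epsilon^jv_j(t,x,\theta),\qquad q=\sum_{j=1}^N\epsilon^{j+1}q_j(t,x,\theta),$$
to be evaluated at $\theta=\phi(x)/\epsilon$. A bar denotes the mean in $\theta$ and a tilde the remainder; the $q_j$ have mean zero. Let $\cW$ be the class of fields that are supported in the $\ell$-tube, vanish at the times when $\chi$ does, and are $O(y(t))$ together with their derivatives. We start with
$$v_1=A\chi\zeta Vf(\theta),\qquad\partial_\theta q_1=-A\chi\zeta\varpi f(\theta).$$
Both belong to $\cW$. Also $\xi(v_1)=0$ and
$$\cM v_1+\partial_\theta q_1\,\xi=A\dot\chi\zeta f\,g_tV=O(\epsilon^N).$$
For $2\le j\le N$ we require
\begin{gather}
\diver\bar v_j=0,\qquad\partial_\theta\xi(v_j)=-\diver v_{j-1},\label{divj}\\
\cM v_j+\partial_\theta q_j\,\xi=-dq_{j-1}-g_t\sum_{i=1}^{j-1}\diver^t(v_i\otimes v_{j-i})-g_t\partial_\theta\sum_{i=2}^{j}\xi(v_i)v_{j+1-i}.\label{momj}
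\end{gather}
Here $d$ and $\diver$ act at fixed $\theta$, the divergence $\diver^t$ is that of $\nabla^t$, and \eqref{momj} holds modulo exact forms independent of $\theta$.

We solve these equations inductively, with $\bar v_j=O(1)$ and $\tilde v_j,q_j\in\cW$. The mean of the right side of \eqref{momj} involves only lower orders. So Proposition~\ref{linear} on $[0,t_1]$ gives $\bar v_j=\dot w_j$, which is invariant by uniqueness. Next, \eqref{divj} determines $\xi(\tilde v_j)\in\cW$. Now the whole right side of \eqref{momj} is known. Its oscillating part lies in $\cW$, since every term of it has a factor in $\cW$.

Write $\tilde v_j=\xi(\tilde v_j)e_*+V_j$, where $e_*=O(1)$ is a constant vector with $\xi(e_*)=1$. Restricted to $\ker\xi$, the oscillating part of \eqref{momj} is the amplitude ODE for $V_j$ with a source in $\cW$ of mean zero. We solve it with $V_j(t_0)=0$. By \eqref{propagator}, applied to this equation and its derivatives, $V_j\in\cW$. Evaluating \eqref{momj} on $e_*$ then gives $q_j\in\cW$.

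Since $\diver^t(v\otimes v)=\nabla^t_vv+(\diver v)v$, substitution of $\theta=\phi/\epsilon$ yields
\begin{equation}\label{residual}
\diver v=O(\epsilon^N),\qquad\cM v+g_t\nabla^t_vv=\text{exact}+O(\epsilon^N).
\end{equation}
The errors are functions of $(t,x,\theta)$ whose derivatives obey the same bounds.

\emph{The approximate geodesic.} Let $Y$ be the flow of $v$ with $Y_0=\id$, and put $\bar X=X\circ Y$. The field $(v,\epsilon^{-1}d\phi(v))$ on $M\times\R/2\pi\mathbb Z$ is tangent to the graph $\theta=\phi/\epsilon$. Because $\xi(v_1)=0$, it is $O(\epsilon)$ with its derivatives. For small $\epsilon$ its flow is therefore $O(\epsilon)$-close to the identity with its derivatives. Hence
\begin{equation}\label{Xbar}
\bar X=X+\epsilon f(\theta)\,dX\,W+O(\epsilon^2),\qquad W=A\zeta\int_{t_0}^t\chi V,
\end{equation}
as a function of $(t,x,\theta)$, with derivatives, evaluated at $\theta=\phi(x)/\epsilon$. In particular,
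\begin{equation}\label{dXbar}
d\bar X=dX(\id+f'W\otimes\xi)+O(\epsilon),
\end{equation}
and this may be differentiated twice in time. Now $\xi(W)=0$ and $\cM\dot W=A\chi\zeta\varpi\xi+O(\epsilon^N)$. So \eqref{jacobi}, \eqref{dXbar}, and \eqref{ellchoice} give
$$\bar\cH=\cH-A\chi\zeta\varpi f'\,\kappa^\sharp\otimes\kappa+O(\epsilon)\le\Lambda+\frac1{2Q}+O(\epsilon).$$

We check (ii) and (iii) for $\bar X$, with room to spare when $\epsilon$ is small. The initial velocity is $u(0)+(X_0)_*v(0)$, so the $W^{1,k}$ bound follows from \eqref{ellchoice}. Labels at distance at least $Q^{-1}$ from the orbit of $a$ never meet the $\ell$-tube under $Y$. There \eqref{Xbar} does not depend on $\theta$, and the same is true for $t\le t_0$ in case (a). This proves (ii).

For (iii), choose $a_\rho=a+O(\epsilon)$ continuously with $f'(\phi(a_\rho)/\epsilon)=\rho$. At this label $W=A(y-y(t_0))e+O(\epsilon)$ modulo $K$, so \eqref{Xbar} and \eqref{dXbar} give the first two formulas. The swirl of $\bar X$ is $(\sigma+g_t(v,K))\circ Y$. Its differential at time $t_0$ is $d\sigma-\rho A\chi(t_0)sy(t_0)\xi+O(\epsilon)$. This gives the third formula, since either $\chi(t_0)=1$ or $y(t_0)\le\epsilon^N$.

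\emph{The exact geodesic.} Each spatial derivative costs at most a factor $O(\epsilon^{-1})$. By \eqref{compose}, \eqref{residual}, and \eqref{Xbar},
$$\lVert\bar X\rVert_{\bar r}\lesssim\epsilon^{1-\bar r},\qquad\lVert\Jac\bar X-1\rVert_{\bar r}+\lVert\PP\cE(\bar X)\rVert_{\bar r}\lesssim\epsilon^{N-\bar r-2}.$$
For small $\epsilon$, Proposition~\ref{shadow} thus applies with $\epsilon^{-\bar r}$ in place of $Q$. It gives a geodesic $X'$ with polynomial bounds of all orders and $\lVert X'-\bar X\rVert_k\le\epsilon^{\bar r}$. This correction changes $\cH$ and the quantities in (ii) and (iii) by $O(\epsilon)$.
\end{proof}

\section{The double zero and its return}\label{sec:return}

The shear of the new wave is proportional to $\dot y$. If $\dot y(t_1)$ is small and negative, then \eqref{ode} and (R4) show that $\dot y$ is close to having a double zero at $t_1$.

\begin{definition}
An equivariant geodesic is \emph{primed at size $Q$} if for every $\delta\in(0,Q^{-1}]$ it has a ray of size $Q$ with $\delta/Q\le-\dot y(t_1)\le\delta$.
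\end{definition}

This property persists when $Q$ is increased. Our main point is that it passes from $X$ to $X'$, and that a gain of order $\log Q$ is turned into a gain of $Q$.

\begin{proposition}\label{step}
For every $k\ge4$ there are $r$, $C$, and $C_m$ with the following property. Let $Q\ge C$, and let $X$ be an equivariant geodesic with $\lVert X\rVert_r\le Q$ and $\cH\le\Lambda\le2$. Suppose that $X$ is primed at size $Q$ by rays that all satisfy (a), or all satisfy (b).

Then, for one of these rays, there is an equivariant geodesic $X'$ on $[0,t_1]$ with properties (i) and (ii) of Proposition~\ref{wave} and with $\lVert\nabla u'(t_1)\rVert_\infty\ge Q$. It is primed at size $Q^{C_0}$ by rays of gain at least $Q$, whose labels are within $Q^{-1}$ of $a$ and whose intervals lie in $[t_1-\frac1{2Q},t_1]$.
\end{proposition}

\begin{proof}
Take the ray that belongs to $\delta=Q^{-C_*}$. Let $e_*$ be the shortest vector in $\R^2$ with $\xi(e_*)=1$, and put $E_*=Fe_*$. Evaluating at $t_1$, define
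$$m_1=|E|^2,\qquad\nu=\frac{s\dot\Gamma}{m_1},\qquad\alpha=-sG(E_*),\qquad\tau=\sqrt{-2\dot y/\nu}.$$
At $t_1$ we have $G=G(E_*)\kappa$, since $\Gamma=0$. So by (R4) the numbers $m_1,\nu,\alpha$ are positive, and they and their inverses are $O(1)$. Hence $\delta\lesssim\tau^2\lesssim\delta$. The exponents hidden in $O(\cdot)$ in this proof do not depend on $C_*$. We take $C_*$ so large that each of the finitely many terms $O(\tau)$ is as small as required.

Apply Proposition~\ref{wave} with
$$A=\frac{576\,\alpha}{\nu^2m_1\tau^4},$$
and with $Q$ replaced by a fixed power of $Q$ that exceeds $\tau^{-20}$. We obtain $X'$ with (i) and (ii). The errors in (iii) are at most $\tau^{20}$, and they are absorbed in the error terms below. It remains to find the rays.

\emph{The new amplitude equation.} Put $t_*=t_1-\tau$ and $t=t_*+\tau x$ for $0\le x\le1$. By \eqref{ode}, $y$ is $O(1)$ in $C^4$, and $\ddot y(t_1)=O(\tau^2)$ and $\dddot y(t_1)=\nu+O(\tau^2)$. Taylor's formula gives $\dot y=\frac12\nu\tau^2(x^2-2x+O(\tau))$. Therefore, in $C^1$ with respect to $x$,
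$$y(t)-y(t_*)=-\tfrac16\nu\tau^3\big(x^2(3-x)+O(\tau)\big),\qquad s\Gamma=\nu m_1\tau\big(x-1+O(\tau)\big).$$
For $\frac1{256}\le\rho\le1$ put
$$\lambda=4\sqrt\rho\in[\tfrac14,4],\qquad D(x)=\lambda x^2(3-x),\qquad b_0=\frac{6\alpha\lambda}{\nu m_1\tau}.$$
Then $m_1b_0^2=\rho A\alpha\tau^2$, and
$$b:=\rho A\big(y(t)-y(t_*)\big)=-b_0\big(D+O(\tau)\big).$$
At the label $a_\rho$ choose
$$e'=e_*-\rho A\big(y(t_*)-y(t_0)\big)e,\qquad\xi'(e')=0,\qquad\xi'(e)=-1 .$$
Both $e'$ and $\xi'$ are $O(\tau^{-4})$. By (iii), up to errors $O(\tau^{16})$ we have $E'=E_*+bE$, $\kappa'(E)=-1$, $\kappa'(E_*)=b$, and $s'=d\sigma(e_*)-\rho Asy(t_*)$. Consequently
\begin{equation}\label{newdata}
E'=-b_0\big(DE+O(\tau)\big),\quad\kappa'=-b_0\big(D\kappa+O(\tau)\big),\quad s'=-\rho As\big(1+O(\tau)\big).
\end{equation}
Likewise $\Gamma'=G(E_*)+b\Gamma+O(\tau)$. Since $D_{xx}=6\lambda(1-x)$, we find
\begin{equation}\label{pq}
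p:=\frac{|E'|^2}{\rho A\alpha\tau^2}=D^2+O(\tau),\qquad q:=\frac{s'\Gamma'}{\rho A\alpha}=1-DD_{xx}+O(\tau),
\end{equation}
where the formula for $q$ holds in $C^1([0,1])$. Both functions are continuous in $\rho$, and equation \eqref{ode} for $X'$ is exactly
$$(pz_x)_x=qz .$$
To leading order, the geometry has disappeared from the problem.

\emph{Growth.} Let $x_0=Q^{-2}$. The function $R=pz_x/z$ satisfies $R_x=q-R^2/p$. For a constant $c>0$ put
$$R^c=D\Big(\frac{3-x}{c}-\lambda x(3-2x)\Big).$$
A direct calculation gives $R^c_x+(R^c/D)^2=(3-x)^2/c^2-DD_{xx}$. So on $[x_0,1]$,
$$R^c_x-q+\frac{(R^c)^2}{p}=\frac{(3-x)^2}{c^2}-1+O(\tau).$$
Thus $c=4$ gives a strict subsolution $R^-$, and $c=1$ gives a strict supersolution $R^+$. Let $R$ be the solution that starts midway between them at $x_0$. It exists on $[x_0,1]$, is continuous in $\rho$, and satisfies $R^-\le R\le R^+$. It defines a positive solution $z$, which we normalize by $z(x_1)=1$ at $x_1=\frac1{30}$.

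Below, $c_1,c_2,\dots$ are positive absolute constants. We have $|z_x/z|\le c_1x^{-2}$, so on $[x_1,1]$ both $z$ and $p$ lie between such constants. On $[x_0,x_1]$ we have $R^-\ge D/3$, and hence
\begin{equation}\label{gain}
\frac{z_x}{z}\ge\frac1{48x^2},\qquad-\log z(x_0)\ge\frac{Q^2-30}{48}.
\end{equation}

\emph{Return.} Let $\Omega=pz_x=Rz$, and consider $\min_{[x_1,1]}\Omega$ as a continuous function of $\rho$. For $\lambda=\frac14$ it is positive, since $R^-/D\ge\frac12-\frac9{32}$. For $\lambda=4$ it is at most $-c_2$, since $R^+(1)=-16$. So for each $\delta_1\in(0,c_2]$ there is a $\rho$ for which the minimum equals $-\delta_1$. Let it be attained at $x_*$. We have $\Omega(x_1)\ge c_3$ and $\Omega_x(1)=q(1)z(1)>0$. Hence $x_1<x_*<1$, and $q(x_*)=0$.

This zero is uniformly simple. Indeed, $\Omega$ falls from $c_3$ to a negative value, so $q\le-c_4$ at some point of $(x_1,x_*)$. The function
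$$h=DD_{xx}=6\lambda^2x^2(3-x)(1-x)$$
is at least $1+c_4/2$ at that point, while $h(x_*)=1+O(\tau)$. Since $\log h$ is concave on $(0,1)$, we get $h_x(x_*)\le-c_5$. By \eqref{pq}, $q_x(x_*)\ge c_5/2$.

\emph{The new rays.} Take the interval $x_0\le x\le x_*$ and the amplitude $y'=z/z(x_*)$. Conditions (R1) and (R2) hold at a size that is a fixed power of $Q$, by \eqref{newdata} and the bounds on $z$. By \eqref{gain}, the gain is at least $Q$ when $Q$ is large. We have just proved the first two conditions in (R4). On $[x_0,1]$, \eqref{newdata} and (R4) for the old ray give
$$-s'\langle\kappa',G'\rangle\ge\rho Ab_0\big(D/Q-O(\tau)\big),\qquad\text{so}\qquad\tau^{-5}\lesssim-s'\langle\kappa',G'\rangle .$$
This gives the third condition in (R4). On the other hand, $\dot y'/y'$ and $\kappa'$ are $O(\tau^{-1})$, and $\nabla_tE'=O(\tau^{-2})$. So the term $2\dot y'\kappa'(\nabla_tE')$ in \eqref{varpi} is $O(\tau^{-4})y'$. The other term dominates it, and (R3) follows.

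At the end of the new interval, $-\dot y'=\delta_1/(\tau p(x_*)z(x_*))$. This is comparable to $\delta_1/\tau$, with absolute constants. Since $\delta_1\in(0,c_2]$ is arbitrary, $X'$ is primed.

Finally, $s'$ is the derivative of $g(u',K)$ along $E'$. By \eqref{newdata}, $\tau^{-3}\lesssim|s'|/|E'|$, whereas $u'=O(1)$ by (ii). Hence $\lVert\nabla u'(t_1)\rVert_\infty\ge Q$.
\end{proof}

\section{Blow-up}

\subsection{The cascade and the classification}

\begin{theorem}\label{main}
Let $K$ be a Killing field on $M$ that generates a circle action and is not parallel. Let $u_*$ be a smooth divergence-free field with $[K,u_*]=0$, and let $1\le p<\infty$ and $\varepsilon>0$. Then there is a smooth divergence-free $u_0$ with
$$[K,u_0]=0,\qquad\lVert u_0-u_*\rVert_{W^{1,p}}<\varepsilon,$$
whose solution $u$ has lifespan $T^*<\varepsilon$, and thus satisfies \eqref{bkm}. Moreover:
\begin{itemize}
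\item $u$ is bounded on $[0,T^*)\times M$;
\item there is one orbit of $K$ such that, outside any neighborhood of it, every spatial derivative of $u$ is bounded on $[0,T^*)$;
\item no nonzero Jacobi field along the geodesic, axisymmetric or not, vanishes at two different times in $[0,T^*)$.
\end{itemize}
\end{theorem}

\begin{proof}
\emph{A primed geodesic.} Choose a point $a$ on a free orbit with $\nabla K\ne0$ at $a$, and center the tube $U$ there. The skew map $\nabla K$ has rank two, so its range is not contained in $\R K$. By \eqref{gravity2}, the linear map $u(a)\mapsto G$ is nonzero. The fields
$$w=(-\partial_2h_1,\ \partial_1h_1,\ h_2),\qquad h_1,h_2\in C_c^\infty(\Sigma),$$
are invariant and divergence-free. Adding a small one to $u_*$, we may assume $G\ne0$ at $a$. Let $e\ne0$ satisfy $G(e)=0$, and consider the geodesic with $X_0=\id$.

We next arrange that $s\dot\Gamma>0$ at $t=0$. In coordinates, $\dot\Gamma(0)=G(\partial_eu)+\dot G(e)$, and $\dot G$ depends only on the values at $a$ of the velocity and the pressure gradient. Add the field $\ell w(x^1/\ell,x^2/\ell)$, where $w(0)=0$ and $\partial_ew(0)=Z$ is any prescribed vector. As $\ell\to0$, this perturbation tends to zero in $W^{1,p'}$ for every finite $p'$. The Laplacian of the pressure is $-\tr(\nabla u)^2-\Ric(u,u)$, so the pressure gradient changes by $o(1)$ uniformly. Therefore $\dot\Gamma(0)$ changes by $G(Z)+o(1)$, while $s$ changes by $g(Z,K)$. These two linear functions of $Z$ are independent, so we can make $s\dot\Gamma(0)>0$.

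Now take $t_1\in(0,\varepsilon)$ small. Move $e$ slightly so that $\Gamma(t_1)=0$, and choose a unit $\xi$ with $-s\langle\kappa,G\rangle>0$ at $t_1$. This quantity stays bounded below as $t_1\to0$. Solve \eqref{ode} with $y(t_1)=1$ and $\dot y(t_1)=-\delta$. If $t_1$ and $\delta$ are small, then $y$ is near $1$ and $\dot y$ is near $0$ on $[0,t_1]$, so $\varpi>0$ by \eqref{varpi}. We may also assume that $t_1^2\cH\le1$.

Fix $t_1$ and rescale time so that $t_1=1$. We obtain a geodesic $X^0$ on $[0,1]$ with $\cH\le1$. It is primed at every large size by rays of type (b).

\emph{The iteration.} Let $r(k)$, $C(k)$, $C_m(k)$ be as in Proposition~\ref{step}. Choose $\mathsf d(k)\ge2$ larger than $C_m(k)$ for all $m\le\max(r(k),r(k+1))$. Choose $\mathsf q(k)\ge4$ so that
$$Q\ge\max\big(C(k),C(k+1)\big)\,\mathsf d(k)\log Q\qquad\text{for all }Q\ge\mathsf q(k).$$
Start with $k_0\ge\max(4,p)$ and a large $Q_0\ge\mathsf q(k_0)$.

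Suppose that $X^j$ satisfies the hypotheses of Proposition~\ref{step} for $k_j$ and $Q_j\ge\mathsf q(k_j)$, with $\Lambda=1+\sum_{i<j}Q_i^{-1}$. Let $X^{j+1}$ be the resulting geodesic, and put $Q_{j+1}=Q_j^{\mathsf d(k_j)}$. The new rays have gain at least $Q_j$, and $\sum Q_i^{-1}\le2/Q_0<1$. By our choices, $X^{j+1}$ satisfies the hypotheses at size $Q_{j+1}$, in case (a), for both $k_j$ and $k_j+1$. Let $k_{j+1}=k_j+1$ if $Q_{j+1}\ge\mathsf q(k_j+1)$, and $k_{j+1}=k_j$ otherwise. The iteration continues indefinitely, and $k_j\to\infty$ because $Q_j\to\infty$.

\emph{The limit.} The intervals $[t_0^j,t_1^j]$ of the rays used are nested, and they shrink to a time $T^*\in[\frac12,1]$. Their labels converge to some $a_\infty$. By (ii), $X^j$ and $\dot X^j$ converge uniformly on $[0,T^*]\times M$. They converge with all derivatives on compact sets that avoid the orbit of $a_\infty$ at time $T^*$.

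The limit $X$ is thus an equivariant geodesic on $[0,T^*)$, with bounded velocity $u$, and $u^j(0)\to u(0)$ in $C^\infty$. The total change of the initial velocity in $W^{1,p}$ is at most a constant times $Q_0^{-1}$. This is as small as we like, also after undoing the rescaling.

Suppose that $u$ extends smoothly past $T^*$. By continuous dependence on the data, the fields $u^j$ for large $j$ are then uniformly bounded in $C^1$ on an interval that reaches beyond $T^*$. This contradicts $\lVert\nabla u^{j+1}(t_1^j)\rVert_\infty\ge Q_j$ and $t_1^j\to T^*$. So $T^*$ is the lifespan.

Consider the orbit of $X_{T^*}(a_\infty)$. By continuity, for $t$ near $T^*$ the points outside a neighborhood of this orbit have labels away from the orbit of $a_\infty$. There all derivatives of $X$ are bounded and $\Jac X=1$, so all derivatives of $u$ are bounded. Finally, $\cH\le2$ on $[0,T^*)$ in rescaled time, and the uniqueness in Proposition~\ref{linear} gives the statement about Jacobi fields.
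\end{proof}

Both assumptions on $K$ are necessary. The two exceptional cases are elementary (cf.~\cite{LMP} for swirl-free flows and~\cite{BO} for flows of cohomogeneity one), and we include them for completeness.

\begin{theorem}\label{classification}
Let $K$ be a nonzero Killing field on a closed, connected, oriented Riemannian 3-manifold. There is a smooth solution of the Euler equations that commutes with $K$ and blows up in finite time if and only if the flow of $K$ is periodic and $K$ is not parallel.
\end{theorem}

\begin{proof}
One direction is Theorem~\ref{main}. Suppose that $K$ is parallel, with $|K|=1$, and write $u=v+\sigma K$ with $v\perp K$. Then $\nabla_Kv=\nabla_vK=0$. So $v$ itself solves the Euler equations, and it transports $\sigma$. Since $\iota_Kdv^\flat=0$, we have $\curl v=hK$ for a function $h$, and the vorticity equation says that $h$ is transported. By \eqref{bkm}, $v$ is global, and hence so is $u$.

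Suppose next that the flow of $K$ is not periodic. Its closure in the isometry group contains a 2-torus, which preserves $u$. The generators $K_1,K_2$ of this torus are independent on a dense set. The swirls $\sigma_i=g(u,K_i)$ are transported by $u$, and Cartan's formula shows that $c=\mu(K_1,K_2,u)$ depends only on time.

If $K_1\times K_2$ vanishes somewhere, then $c=0$. In that case $u$ is tangent to the orbits, the $\sigma_i$ do not change, and $u$ is steady. Otherwise put $Z=K_1\times K_2/|K_1\times K_2|^2$. Then $u$ is linear in $(c,\sigma_1,\sigma_2)$, with fixed smooth coefficients, and $\dot\sigma_i+cZ\sigma_i=0$. Conservation of energy bounds $c$, so all derivatives of $u$ stay bounded on finite intervals.
\end{proof}

\subsection{The 3-sphere and Zeitlin's model}

A nonzero Killing field on the round $S^3$ rotates two orthogonal planes in $\R^4$, and it is never parallel. So it admits blow-up precisely when the two angular speeds are rationally dependent. In particular, \emph{the system \eqref{hopf} has smooth solutions that become singular at one point of $S^2$ in finite time}. If $(\psi,\sigma)$ is such a solution, then so is $(c\psi(ct),1+c\sigma(ct))$ for every $c>0$. Hence blow-up data accumulate in $C^\infty$ at the Hopf field itself.

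We recall the matrix model of~\cite{MP}. Let $S_1,S_2,S_3\in\mathfrak{su}(n)$ be the standard generators of the irreducible representation of $\mathfrak{so}(3)$, and put $\nabla_\alpha=[S_\alpha,\cdot\,]$, $\Delta_n=\sum_\alpha\nabla_\alpha^2$, and $\hbar=2/\sqrt{n^2-1}$. The equations on $\mathfrak{su}(n)\times\mathfrak u(n)$ are
\begin{equation}\label{matrix}
\Delta_n\dot P+\tfrac1\hbar[P,\Delta_nP+B]=0,\qquad\dot B+\tfrac1\hbar[P,B]=0 .
\end{equation}
Their solutions are global, by conservation of energy. The vorticity is measured in~\cite{MP} by
$$\omega_n=\Big\lVert-(\Delta_nP+B)^2-\sum_\alpha(\nabla_\alpha B)^2\Big\rVert^{1/2},$$
where $\lVert\cdot\rVert$ is the spectral norm.

Let $\cT_n\colon C^\infty(S^2)\to\mathfrak u(n)$ be $i$ times the Berezin--Toeplitz quantization. Give $S^2$ total mass one, and let $\lVert\cdot\rVert_2$ be the norm of $\langle A_1,A_2\rangle=-\frac1n\tr(A_1A_2)$. We use the following standard properties~\cite{BMS,CP}:
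\begin{gather}
\nabla_\alpha\cT_nf=\cT_n\{x_\alpha,f\},\qquad\big\lVert\tfrac1\hbar[\cT_nf,\cT_nh]-\cT_n\{f,h\}\big\rVert\le c\hbar\lVert f\rVert_{C^3}\lVert h\rVert_{C^3},\label{T1}\\
|\langle A_1,\cT_nh\rangle|\le\lVert A_1\rVert\,\lVert h\rVert_{L^1},\qquad\langle\cT_nf,\cT_nh\rangle\to\int_{S^2}fh .\label{T2}
\end{gather}

\begin{theorem}\label{zeitlin}
Let $(\psi,\sigma)$ be a smooth solution of \eqref{hopf}, with $\psi$ of mean zero and with finite lifespan $T^*$. Then the solutions of \eqref{matrix} with initial data $(\cT_n\psi(0),\cT_n\sigma(0))$ satisfy
$$\lim_{n\to\infty}\int_0^{T^*}\omega_n(t)\,dt=\infty .$$
\end{theorem}

\begin{proof}
We first claim that for every matrix $\eta$,
\begin{equation}\label{comm}
\lVert[\cT_nf,\eta]\rVert_2\le c\hbar\lVert f\rVert_{C^5}\lVert\nabla\eta\rVert_2 .
\end{equation}
If $f=f(x_3)$, then $\cT_nf$ is diagonal in the eigenbasis of $S_3$. Its $j$th entry is $i$ times the mean of $f$ for the weight $(1+x_3)^{j-1}(1-x_3)^{n-j}$. This weight is the law of the $j$th smallest of $n$ independent uniform points in $[-1,1]$. The mean gap between these points is $2/(n+1)\le\hbar$. So consecutive entries differ by at most $\hbar\lVert f'\rVert_\infty$, and
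$$\lVert[\cT_nf,\eta]\rVert_2\le\hbar\lVert f'\rVert_\infty\lVert\nabla_3\eta\rVert_2 .$$
By equivariance the same holds about any axis. Extending $f$ to $\R^3$ and expanding it in plane waves gives \eqref{comm}.

Fix $T<T^*$. By \eqref{T1}, the pair $(\bar P,\bar B)=(\cT_n\psi,\cT_n\sigma)$ solves \eqref{matrix} on $[0,T]$ up to errors of norm at most $c\hbar$. Put $\eta=P-\bar P$ and $\zeta=B-\bar B$. Since commutators are skew-adjoint derivations,
$$\frac12\frac d{dt}\big(\lVert\nabla\eta\rVert_2^2+\lVert\zeta\rVert_2^2\big)\le\frac1\hbar\sum_\alpha\langle[\nabla_\alpha\bar P,\eta],\nabla_\alpha\eta\rangle+\frac1\hbar\langle[\bar B-\bar P,\eta],\zeta\rangle+c\hbar\big(\lVert\eta\rVert_2+\lVert\zeta\rVert_2\big).$$
As $\eta$ is trace-free, $\lVert\eta\rVert_2\le\lVert\nabla\eta\rVert_2$. So \eqref{comm} and Gr\"onwall's inequality give $\lVert\nabla\eta\rVert_2+\lVert\zeta\rVert_2\le c_T\hbar$ on $[0,T]$.

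For smooth $h$ it follows that
$$\langle\Delta_nP+B,\cT_nh\rangle\to\int(\Delta\psi+\sigma)h,\qquad\langle\nabla_\alpha B,\cT_nh\rangle\to\int\{x_\alpha,\sigma\}h .$$
Each of the four matrices $\Delta_nP+B$ and $\nabla_\alpha B$ has norm at most $\omega_n$, and $|\curl u|^2=(\Delta\psi+\sigma)^2+\sum_\alpha\{x_\alpha,\sigma\}^2$. By \eqref{T2},
$$\lVert\curl u(t)\rVert_\infty\le2\liminf_{n\to\infty}\omega_n(t)\qquad\text{for }t<T^* .$$
Fatou's lemma and \eqref{bkm} finish the proof.
\end{proof}

\section{Outlook}

The results above show that no rate, whether exponential, double exponential, or faster, bounds the vorticity of all smooth solutions of \eqref{hopf}. They do not show that blow-up is stable, or that it occurs for the particular data simulated in~\cite{MP}. Our density statement concerns $W^{1,p}$. It cannot hold in $C^{1,\alpha}$ with arbitrarily short lifespans, since the lifespan is locally bounded below there. Are blow-up data dense in $C^\infty$ if long lifespans are allowed?

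There are also geometric questions. Our singular geodesics have no conjugate points, because the proof depends on an upper bound for $\cH$. Is there an axisymmetric singularity at which conjugate points accumulate? How fast does the integral in Theorem~\ref{zeitlin} diverge with $n$? An answer to the last question would indicate what matrix size is needed to tell a singularity from rapid growth.

\end{document}
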